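\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\bc}{bc}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Af}{\mathbb A_F^\infty}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
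\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\title{Galois representations for closed hyperbolic 3-orbifolds and linking numbers of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the torsion in the homology of closed arithmetic hyperbolic $3$-orbifolds. Let $F$ be an imaginary quadratic field, let $D$ be a quaternion division algebra over $F$, and let $G$ be the algebraic group $D^\times/F^\times$. A compact open subgroup $U=\prod_v U_v\subset G(\Af)$ determines a closed orbifold
\[ X=G(F)\backslash \mathbb H^3\times G(\Af)/U. \]
Let $S$ be the set of places of $F$ above some finite set of rational primes. We assume that $S$ contains the places dividing $6\operatorname{disc}(F)$, and that $U_v$ is hyperspecial for $v\notin S$. Fix a prime $p$. The polynomial ring $\T=\Zp[T_v: v\notin S]$ acts on $H_1(X,\Zp)$ by Hecke operators. Calegari and Venkatesh \cite[Chapter 2]{CV} conjecture that every maximal ideal $\m$ in the support of this module comes from a two-dimensional Galois representation of $F$.

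When $\m$ occurs in characteristic zero, this follows from the Jacquet--Langlands correspondence and \cite{HLTT}. The analogue for the matrix algebra is a theorem of Scholze \cite{Sch}. The known torsion Jacquet--Langlands theorems \cite{CV} compare the orders of homology groups and do not see Hecke eigenvalues, so they cannot transport Scholze's result to $X$.

Scholze's method needs the group to be a Levi subgroup of a group with a Shimura variety. This is the case for $D^\times$ if $D$ has an involution of the second kind, that is, if its ramified places come in pairs $v\neq\bar v$. There is no such involution once $D$ ramifies at an inert place. An example is the algebra over $\Q(i)$ ramified at $3$ and $7$. Our results apply to algebras of this kind. To our knowledge they give the first construction of Galois representations for their torsion classes at large primes $p$.

\begin{theorem}\label{thm_main}
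Let $\m\subset\T$ be a maximal ideal with finite residue field $k$, and let $a_v\in k$ be the image of $T_v$. Assume the following.
\begin{enumerate}
\item The set of ramified places of $D$ is stable under complex conjugation.
\item We have $p\nmid q_v(q_v^2-1)$ for all $v\in S$, where $q_v$ is the norm of $v$.
\item The $k$-vector space $H_1(X,\Zp)/\m$ has dimension one.
\item The set $S$ contains the two places $\lambda,\bar\lambda$ above a split prime $\ell\geq5$, the group $U$ is hyperspecial at both, and $T_\lambda$ acts on $H_1(X,\Zp)/\m$ by a scalar $a_\lambda\neq0,\pm(\ell+1)$.
\end{enumerate}
Then there is a continuous semisimple representation $\bar\rho_\m:\Gal_F\to\GL_2(\bar k)$ which is unramified at every $v\notin S$ prime to $p$ and satisfies there
\[ \det(x-\bar\rho_\m(\Frob_v))=x^2-a_vx+q_v. \]
\end{theorem}

Let $\T_\m$ be the image of $\T$ in $\End(H_1(X,\Zp)_\m)$ when this localization is finite. We can then lift $\bar\rho_\m$ to $\T_\m$, modulo an ideal whose exponent of nilpotence is an absolute constant.

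\begin{theorem}\label{thm_lift}
Suppose in addition that $H_1(X,\Zp)_\m$ is finite and that $\bar\rho_\m$ is irreducible. Then there is an ideal $I\subset\T_\m$ with $I^8=0$ and a continuous representation $\rho_\m:\Gal_F\to\GL_2(\T_\m/I)$ which is unramified at every $v\notin S$ prime to $p$ and satisfies there $\det(x-\rho_\m(\Frob_v))=x^2-T_vx+q_v$.
\end{theorem}

The simplest case is that in which $H_1(X,\Z)$ is finite and $p$ divides its order exactly once. Condition (3) then holds for every $S$, and we may add $\ell$ to $S$. Condition (4) asks only for a single good split prime $\ell\not\equiv0,\pm1\bmod p$ with $a_\lambda\neq0,\pm(\ell+1)$.

We do not prove the whole conjecture. Conditions (1) and (3) are real restrictions, and the argument depends on both.

The proof has three steps. First, let $K\subset D$ be a quadratic extension of $F$. We show that certain sums of linking numbers of the closed geodesics attached to $K$ are equal to linking numbers in a $6$-manifold for $\PGL_2(K)$. The underlying matching of orbits is that of Jacquet's relative trace formula \cite{Jac,JC}. We make it $p$-integral and apply it to Green currents. Linking numbers modulo $\Z$ detect torsion, so this carries $\m$ to $\PGL_2(K)$ provided that one of the sums is non-trivial at $\m$. Linking numbers of arithmetic geodesics have been related to modular forms in a different way by Christensen \cite{Chr1,Chr2}.

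Second, the sums in question are the coefficients of a square in a group ring of characteristic $p$, where non-zero elements can have square zero. We deal with this by choosing auxiliary primes for the torus, in the manner of Taylor and Wiles \cite{TW}.

Third, Galois representations over $K$ are available only if $K$ is CM, and geodesics with CM splitting field form a thin set. Condition (1) provides orientation-reversing isometries in the commensurator of $X$, and their squares have real trace. We show that these squares detect $\m$, even after a sieve which controls their conductors. The resulting representations over many CM fields descend to $F$.

In \S\ref{sec_prelim} we recall what is known over CM fields and carry out the second step. The first step occupies \S\ref{sec_link}. The third step and the proofs of the theorems are in \S\ref{sec_cm}.

\subsection{Notation}

We write $\Gal_F$ for the absolute Galois group, $\Frob_v$ for a geometric Frobenius element, and $\mathfrak p_v\subset\cO_v\subset F_v$ for the local maximal ideal, ring and field. A place $v$, or the rational prime below it, is \emph{banal} if $p\nmid q_v(q_v^2-1)$. The group of elements of reduced norm one is $D^1$.

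We fix $\m$ satisfying conditions (2)--(4). Condition (1) is needed only in \S\ref{sec_cm}. We also fix an even integer $n\geq2$ with
\begin{equation}\label{eq_n} \ell^{n-1}>2(p-1)|k|. \end{equation}
Homology has coefficients in $\Zp$ unless others are shown. Condition (2) forces $p\geq5$. Finite subgroups of $G(F)$ have order divisible only by $2$ and $3$, so $X$ satisfies Poincar\'e duality over $\Zp$.

Let $\varphi:H_1(X)\to k$ be a surjection of $\T$-modules. For $g\in G(\Af)$ put $\Gamma_g=G(F)\cap gUg^{-1}$, and let $\varphi_g:\Gamma_g\to k$ be the homomorphism induced by $\varphi$. If $U_v$ is hyperspecial, we regard $g_vU_v$ as a vertex of the Bruhat--Tits tree and denote it by $g_v$.

\section{Preliminaries}\label{sec_prelim}

\subsection{Galois representations over CM fields}\label{sec_galois}

Let $K/F$ be a quadratic extension, let $\DD=\mathbb H^3\times\mathbb H^3$, and let
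\[ Y=\PGL_2(K)\backslash\DD\times\PGL_2(\mathbb A_K^\infty)/U_Y. \]
Here $U_Y$ is a product of local compact open subgroups. We take it to be a proper principal congruence subgroup above $\ell$, and hyperspecial above each $v\notin S$ which splits in $K$. Let $\T_K$ be the polynomial ring over $\Zp$ on the operators $T_w$, for $w$ above these split places. Let $J\subset\T_K$ be the annihilator of $H_*(Y)\oplus H^*(Y)$. Finally, let $S_K$ be a finite set of rational primes containing $p$, the primes below $S$, and the primes ramified in $K$, outside which $U_Y$ is hyperspecial.

\begin{proposition}\label{prop_cm}
Suppose that $K$ is CM and unramified at $p$. Let $B$ be a finite local $\Z_p$-algebra with residue field $k$, and let $b:\T_K/J\to B$ be a homomorphism.
\begin{enumerate}
\item There is a continuous semisimple $\bar\rho_K:\Gal_K\to\GL_2(\bar k)$, unramified outside $S_K$, such that $\bar\rho_K(\Frob_w)$ has characteristic polynomial $x^2-b(T_w)x+q_w$ for each $w$ outside $S_K$ which is split over $F$.
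\item If $\bar\rho_K$ is irreducible, there is a representation with the same properties over $B/I_1$, for some ideal $I_1$ with $I_1^4=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde Y$ be the corresponding space for $\GL_2(K)$. Its level is a principal congruence subgroup above $\ell$, and elsewhere is the maximal compact subgroup of the preimage of $U_Y$. Let $\cO$ be the ring of integers of a large $p$-adic field. Let $\widetilde\T$ be the algebra generated by the Hecke operators away from $S_K$ in $\End_{\mathbf D(\cO)}(R\Gamma(\widetilde Y,\cO))$.

We use two known results. By \cite[Theorem 5.4.1]{Sch}, each maximal ideal $\mathfrak n$ of $\widetilde\T$ has an associated semisimple representation, unramified outside $S_K$, with the Hecke polynomials as its Frobenius polynomials. By \cite[Theorem 1.3]{NT}, if this representation is absolutely irreducible, then it lifts, with the same properties, to $\widetilde\T_{\mathfrak n}$ modulo an ideal whose fourth power is zero.

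Each component of $Y$ has a covering of $2$-power degree, given by a subgroup of $\SL_2(K)$, which maps to $\widetilde Y$. Hence $H^*(Y,M)\to H^*(\widetilde Y,M)$ is injective for every $\Z_p$-module $M$. The central Hecke operators act trivially on the image. Taking $M=\cO$ and $M=\cO[1/p]/\cO$, we see that the Hecke algebra of $H_*(Y,\cO)\oplus H^*(Y,\cO)$ away from $S_K$ is a quotient of $\widetilde\T$.

Let $\T'$ be its $\Z_p$-subalgebra generated by the $T_w$ with $w$ split over $F$. Then $b$ induces a map $\T'\to B$, and the first assertion follows. For the second, take the product of the lifts over all maximal ideals above $\ker(\T'\to k)$. Split Frobenius elements are dense, so the characteristic polynomials of this product have coefficients in the image of $\T'$. We push the resulting determinant to a quotient of $B$ and apply \cite[Theorem 2.22]{Che}.
\end{proof}

\subsection{Closed geodesics}

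Let $K\subset D$ be a quadratic extension of $F$, with conjugation $z\mapsto z^*$ and norm $N$. Choose $j\in D^\times$ with $jz=z^*j$ for $z\in K$. Let $E=K^\times/F^\times\subset G$, and let $E_v^0$ be the maximal compact subgroup of $E_v=E(F_v)$. The torus $E$ preserves a geodesic $\mathfrak a\subset\mathbb H^3$, which we orient. For $g\in G(\Af)$ put
\[ E_g=E(\Af)\cap gUg^{-1},\qquad \cC_g=E(F)\backslash E(\Af)/E_g. \]
Let $Z(g)$ be the cycle $(E(F)\cap E_g)\backslash\mathfrak a\times\{g\}$ in $X$, with its orbifold multiplicity. Define
\[ f_g=\sum_{a\in\cC_g}\varphi(Z(ag))\,[a]\in k[\cC_g]. \]
Since $j$ reverses $\mathfrak a$ and inverts $E$, we have
\begin{equation}\label{eq_j} Z(ajg)=-Z(a^{-1}g). \end{equation}

The cycle $T_vZ(g)$ is a sum over the orbits of $E(F)\cap E_g$ on the neighbours of $g_v$. This gives two norm relations, familiar from the theory of Heegner points. In both, $g'$ is obtained from $g$ by moving $g_v$ to a neighbour.
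\begin{itemize}
\item[(N1)] Suppose that $v\notin S$ splits in $K$, that $g_v$ is on the apartment of $E_v\cong F_v^\times$, and that $g'_v$ is not. Then $E_{g',v}=1+\mathfrak p_v$, and $f_{g'}$ maps to $(a_v-[\varpi_v]-[\varpi_v]^{-1})f_g$ in $k[\cC_g]$, where $\varpi_v$ is a uniformizer.
\item[(N2)] Suppose that $v=\lambda$ is inert in $K$, and let $o$ be the vertex fixed by $E_\lambda$. Suppose that $g_\lambda\neq o$, and that $g'_\lambda$ is further from $o$. Then $f_{g'}$ maps to $a_\lambda f_g-f^-$, where $f^-$ is invariant under the stabilizer in $E_\lambda$ of the \emph{parent} of $g_\lambda$, meaning its neighbour in the direction of $o$.
\end{itemize}

\begin{definition}\label{def_good}
The pair $(K,g)$ is \emph{good} if the following conditions hold.
\begin{enumerate}
\item Every finite place $v$ is of at least one of two types:
\begin{itemize}
\item[(a)] $U_v$ is hyperspecial, $v$ is unramified in $K$, and $E_v^0$ fixes $g_v$;
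\item[(b)] $E_v^0$ has pro-order prime to $p$.
\end{itemize}
\item The places $\lambda,\bar\lambda$ are inert in $K$, the place $\bar\lambda$ is of type (a), and $g_\lambda$ is at distance $n$ from $o$.
\item We have $\varphi(Z(\sigma g))\neq\varphi(Z(g))$ for some $\sigma\in E_\lambda$ fixing the parent of $g_\lambda$.
\end{enumerate}
\end{definition}

Banal places are of type (b). So are places prime to $p$ which ramify in $K$.

\subsection{Auxiliary primes}

\begin{proposition}\label{prop_square}
Let $(K,g)$ be good. There is an element $g^+\in G(\Af)$, differing from $g$ only at places split in $K$, with the following property. Let $g_1$ be obtained from $g^+$ by moving one step away from $o$ at $\lambda$, and let $g_2=jg^+$. Then for some function $\omega:\cC_{g_2}\to\Z$ we have
\begin{equation}\label{eq_sum}
\sum_{a_1\in\cC_{g_1}}\sum_{a_2\in\cC_{g_2}}\omega(a_1/a_2)\,\varphi(Z(a_1g_1))\,\varphi(Z(a_2g_2))\neq0.
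\end{equation}
\end{proposition}

\begin{proof}
Let $P$ be the Sylow $p$-subgroup of $\cC_g$. Then $\bar k[\cC_g]$ is a product of copies of the local ring $\bar k[P]$, indexed by the characters $\chi:\cC_g\to\bar k^\times$.

The pro-$\ell$ part of $E_\lambda$ is isomorphic to $\Z_\ell$, and the stabilizer of a vertex at distance $i\geq1$ from $o$ is $\ell^{i-1}\Z_\ell$. Thus $\sigma^\ell\in E_g$, while $(1-[\sigma])f_g\neq0$. So there is a $\chi$ with $\chi(\sigma)\neq1$ and $f_{g,\chi}\neq0$. Its order is at least $\ell^{n-1}$. We also view $\chi$ as a character of $\Gal_K$.

Choose $e$ with $p^e>2|P|$. Let $\mathrm{Sel}\subset K^\times/K^{\times p^e}$ be the finite group of classes all of whose valuations are divisible by $p^e$. Let $\alpha\in\mathrm{Sel}$ be non-trivial. As $p$ is odd, the field $M=K(\mu_{p^e},\alpha^{1/p^e})$ is larger than $K(\mu_{p^e})$. By \eqref{eq_n}, the character $\chi$ takes more than $2|k|$ values on each coset of $\Gal_M$. The Chebotarev theorem therefore gives infinitely many places $w$ of $K$, split over $F$, such that
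\[ \alpha\notin K_w^{\times p^e},\qquad \chi(\Frob_w)+\chi(\Frob_w)^{-1}\notin k. \]
Choose one for each $\alpha$, lying above a place $v\notin S$ of type (a) and prime to $p$. Let $\cQ$ be the set of these $v$. Define $g^+$ by moving $g_v$ off the apartment for each $v\in\cQ$. By (N1), the image of $f_{g^+,\chi}$ in $\bar k[P]$ is a unit multiple of $f_{g,\chi}$, and so is non-zero.

We claim that the $p^e$-torsion of $\cC_{g^+}$ has trivial image in $P$. Identify $E$ with the norm one torus of $K$. Suppose that $a^{p^e}=\alpha u$, with $a\in E(\Af)$, $\alpha\in E(F)$ and $u\in E_{g^+}$. Then $\alpha$ defines a class in $\mathrm{Sel}$ which is locally trivial above $\cQ$, so $\alpha=\beta^{p^e}$ with $\beta\in K^\times$. Since $\mu_p(F)=1$, we have $N\beta=1$. Hence $a/\beta\in\prod_vE_v^0$. This group has trivial image in $P$, by the first condition of Definition \ref{def_good}.

By the claim, each character of $P$ becomes a $p^e$-th power on $\cC_{g^+}$. Writing $P=\prod_i\Z/p^{e_i}$, we can thus factor $\cC_{g^+}\to P$ through $\widetilde P=\prod_i\Z/p^{e_i+e}$. Consider the image of $f_{g^+,\chi}$ in
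\[ \bar k[\widetilde P]=\bar k[x_1,x_2,\dots]/(x_i^{p^{e_i+e}}). \]
It survives in $\bar k[P]$, so its lowest homogeneous part has degree at most $|P|$. Its square is non-zero because $p^e>2|P|$. Therefore $f_{g^+,\chi}^2\neq0$.

Let $f'$ be the image of $f_{g_1}$ in $k[\cC_{g^+}]=k[\cC_{g_2}]$. By (N2) we have $f'_\chi=a_\lambda f_{g^+,\chi}$, so $f'f_{g^+}\neq0$. By \eqref{eq_j}, the sum \eqref{eq_sum} is the value of $\omega$ on $-f'f_{g^+}$.
\end{proof}

\section{Linking numbers}\label{sec_link}

Throughout this section $(K,g)$ is a good pair, and $g_1,g_2,\omega$ are as in Proposition \ref{prop_square}. We write $\eta$ for the quadratic character of $K/F$.

\subsection{Two quadratic spaces}

Let $V$ be the space of Hermitian matrices
\[ (a,z,c)=\begin{pmatrix}a&z\\z^*&c\end{pmatrix},\qquad a,c\in F,\ z\in K. \]
For such a matrix put $m=ac$. For an element $z+z'$ of $D=K\oplus Kj$ put $m=z'^2\in F$. In both cases let $Q=N(z)-m$. This is minus the determinant on $V$ and the reduced norm on $D$. Let $V^\circ\subset V$ be the locus $Q\neq0$. Call an element \emph{regular} if $N(z)\,m\,Q\neq0$.

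The group $G\times G$ acts on $G=D^\times/F^\times$ by left and right translation. The group $\PGL_2(K)$ acts on $V^\circ/F^\times$ by change of basis. Its diagonal torus $A=\{\diag(u,1)\}\cong K^\times$ acts by $(a,z,c)\mapsto(N(u)a,uz,c)$. Both $E\times E$ and $A$ map onto $E$, by $(e_1,e_2)\mapsto e_1/e_2$ and by $u\mapsto uF^\times$.

Regular rational orbits of either torus are free. Each has a representative with $z=1$, and is determined by the value of $m$ on that representative. For $A$, every $m\in F^\times-\{1\}$ occurs. For $E\times E$, exactly those in $j^2N(K^\times)$ occur.

Suppose that $v$ splits in $K$; this includes the infinite place. Write $z=(z_1,z_2)$. We identify $V_v$ and $D_v$ with $M_2(F_v)$ by
\[ (a,z,c)\mapsto\begin{pmatrix}z_1&a\\c&z_2\end{pmatrix}\quad\text{and}\quad z\mapsto\begin{pmatrix}z_1&0\\0&z_2\end{pmatrix},\ \ j\mapsto\begin{pmatrix}0&1\\j^2&0\end{pmatrix}. \]
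The resulting isomorphism $V_v\cong D_v$ preserves $z$ and $m$. It identifies $\PGL_2(K_v)$ with $G(F_v)^2$, and $A_v$ with $E_v^2$, compatibly with the maps to $E_v$. At a finite split place, let $\Phi_v$ be the characteristic function of $U_v$, and let $U_{Y,v}=U_v\times U_v$.

Now let $v$ be non-split, and put $\Phi'_v(x)=1_{U_v}(g_{1,v}^{-1}xg_{2,v})$. Give $E_v$ volume one. Normalize the Haar measure of $F_v^\times$ so that $\cO_v^\times$ has volume one if $v$ is of type (a), and $1+\mathfrak p_v$ has volume one otherwise.

\begin{lemma}\label{lem_match}
For each non-split $v$ there is a locally constant function $\Phi_v:V_v^\circ\to\Zp$, of compact support modulo $F_v^\times$, which satisfies $\Phi_v(sx)=\eta_v(s)\Phi_v(x)$ for $s\in F_v^\times$ and
\begin{equation}\label{eq_match}
\int_{F_v^\times}\Phi_v(sm,z,s^{-1})\,\eta_v(s)\,ds=\int_{z'\in K_vj,\ z'^2=m}\Phi'_v(z+z')\,dz'
\end{equation}
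for all regular $(z,m)$. Here $dz'$ is the $E_v$-invariant probability measure, and an empty integral is zero. Moreover:
\begin{enumerate}
\item If $v$ is of type (a), then $\Phi_v$ is invariant under $\PGL_2(\cO_{K_v})$, and $Q$ has even valuation on the supports of $\Phi_v$ and $\Phi'_v$.
\item The supports of $\Phi_\lambda$ and $\Phi'_\lambda$ consist of regular elements on which $Q$ has odd valuation.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $v$ is of type (a). Then $\Phi'_v$ is the characteristic function of $F_v^\times\cR^\times$, where $\cR$ is the maximal order containing $\cO_{K_v}$. Let $\Phi_v$ be supported on the multiples of unimodular Hermitian matrices, and equal to $1$ on those matrices. Both sides of \eqref{eq_match} vanish unless $Q$ has even valuation, and we may then rescale so that $Q$ is a unit. Both sides now vanish unless $z$ and $m$ are integral. In that case the left side is $\sum_{i=0}^{v(m)}(-1)^i$. The right side is $1$ or $0$ according as $v(m)$ is even or odd, so they agree.

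Suppose instead that $v$ is not of type (a), so that it is of type (b). Write $\Phi'_v(x)=\int\phi'(sx)\,ds$ with $\phi'\in C_c^\infty(D_v^\times,\Z)$. It is enough to find $\phi\in C_c^\infty(V_v^\circ,\Zp)$ related to $\phi'$ by \eqref{eq_match}. Indeed, a change of variables then shows that $\Phi_v(x)=\int\phi(sx)\eta_v(s)\,ds$ has the required property.

Dividing the support of $\phi'$ into small boxes, we may assume that $\phi'(z+z')=1_{B_1}(z)1_{B_2}(z')$ for balls $B_1,B_2$. The right side of \eqref{eq_match} is then $1_{B_1}(z)R(m)$. The function $R$ takes values in $\Zp$, because $E_v$ has pro-order prime to $p$. If $0\notin B_2$, then $R\in C_c^\infty(F_v^\times)$. If $0\in B_2$, then $R$ is the restriction of $\frac12(1+\eta_v(j^2m))$ to a small ball about $0$. In either case
\[ R=R_1+\eta_vR_2,\qquad R_1,R_2\in C_c^\infty(F_v,\Zp), \]
with $R_2=0$ in the first case. Choose an open subgroup $B_0\subset1+\mathfrak p_v$ on which $\eta_v$ is trivial. Its volume is a unit in $\Zp$. We can take
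\[ \phi(a,z,c)=\operatorname{vol}(B_0)^{-1}\,1_{B_1}(z)\big(1_{B_0}(c)R_1(ac)+1_{B_0}(a)R_2(ac)\big). \]

An element of the support of $\Phi'_\lambda$ moves a vertex at distance $n$ from $o$ to one at distance $n+1$. So $Q$ has odd valuation there. Both $N(z)$ and $m$ are norms from the unramified extension $K_\lambda$, so neither can vanish. Thus only the first case occurs at $\lambda$, and every value of $(z,m)$ on the support of $\Phi_\lambda$ is also taken on that of $\Phi'_\lambda$.
\end{proof}

We take $U_{Y,v}=\PGL_2(\cO_{K_v})$ at the non-split places $v\neq\bar\lambda$ of type (a). At the remaining non-split places we take a sufficiently deep principal congruence subgroup fixing $\Phi_v$. This defines a manifold $Y$ as in \S\ref{sec_galois}. Put $\Phi=\prod_v\Phi_v$ and $Y'=X\times X$. The ring $\T_K$ acts on cycles in both $Y$ and $Y'$. On $Y'$, the two operators above $v$ act as $T_v\otimes1$ and $1\otimes T_v$.

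\subsection{Special cycles}

For $x\in\PGL_2(\C)$ let $\DD_x=\{(xP,P):P\in\mathbb H^3\}\subset\DD$, oriented by the second factor. Let $\mathfrak F=\mathfrak a\times\mathfrak a\subset\DD$.

Let $\cZ'$ be the diagonal of $Y'$. Its preimage on the sheet $\DD\times\{(b_1,b_2)\}$ is $\sum_{x\in G(F)}1_U(b_1^{-1}xb_2)\DD_x$. Let $\cZ$ be the $3$-cycle in $Y$ whose preimage on $\DD\times\{b\}$ is
\[ \sum_{x\in V^\circ(F)/F^\times}\Phi(b^{-1}x)\,\DD_x. \]
This is well defined because $\eta$ is trivial on $F^\times$ and at infinity.

Let $g_Y$ have components $(g_{1,v},g_{2,v})$ at split places and $1$ elsewhere. At split places give $E_{g_1,v}\times E_{g_2,v}$ volume one. At non-split places, measure $A_v$ using the sequence $1\to F_v^\times\to A_v\to E_v\to1$. Define locally finite $2$-cycles $C$ in $Y$ and $C'$ in $Y'$ by
\begin{align*}
\int_C\alpha&=\int_{A(F)\backslash\mathfrak F\times A(\Af)}\omega(u)\,\alpha(\,\cdot\,,ug_Y)\,du,\\
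\int_{C'}\alpha&=\int_{E(F)^2\backslash\mathfrak F\times E(\Af)^2}\omega(e_1/e_2)\,\alpha(\,\cdot\,,e_1g_1,e_2g_2)\,de_1\,de_2,
\end{align*}
for compactly supported $2$-forms $\alpha$. The groups $A(\Af)\cap g_YU_Yg_Y^{-1}$ and $E_{g_1}\times E_{g_2}$ have volume in $\Zp^\times$. Hence $C$ is a finite $\Zp$-linear combination of properly immersed flat cylinders, and up to a unit
\begin{equation}\label{eq_C}
C'=\sum_{a_1,a_2}\omega(a_1/a_2)\,Z(a_1g_1)\times Z(a_2g_2).
\end{equation}

\begin{lemma}\label{lem_disjoint}
The cycle $\cZ$ is compact. Let $t\in\T_K$, and suppose that $\DD_x$ occurs in $t\cZ$ on a sheet $\DD\times\{ug_Y\}$, or in $t\cZ'$ on a sheet $\DD\times\{(e_1g_1,e_2g_2)\}$. Then $x$ is regular and $\DD_x\cap\mathfrak F=\emptyset$.
\end{lemma}

\begin{proof}
By \cite[Theorem 6.9]{BHC}, the cycle $\cZ$ has finitely many components. For each $x$ which occurs in it, $Q(x)$ has odd valuation at $\lambda$. So the Hermitian form $x$ is anisotropic, and the corresponding component is compact.

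The operator $t$ changes nothing above $\ell$. By Lemma \ref{lem_match}, an element $x$ as in the statement is regular, and $N(z)/Q(x)\in F^\times$ has odd valuation at $\lambda$ and even valuation at $\bar\lambda$. This ratio is therefore not rational, and hence not real. If $\DD_x$ met $\mathfrak F$, then $x$ would lie in the double coset of a unitary matrix under the diagonal torus, and the ratio would lie in $[0,1]$.
\end{proof}

\subsection{Comparison of linking numbers}

Let $\cZ_0$ be a compact $3$-cycle in $Y$ or $Y'$, and let $C_0$ be a locally finite $2$-cycle disjoint from it. Suppose that $\cZ_0$ is zero in rational homology and that $C_0$ is zero in rational Borel--Moore homology. Then $\Lk(\cZ_0,C_0)\in\Q$ is defined as the intersection number of $C_0$ with a compact chain bounding $\cZ_0$.

Let $\square$ be the Hodge Laplacian. Fix an even Schwartz function $h$ with $h(0)=1$ and compactly supported Fourier transform. For $\tau\geq1$ put
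\[ h_\tau=h(\tau\sqrt\square),\qquad \Psi_\tau=\frac{1-h(\tau\sqrt\square)}{\square}. \]
Both operators have finite propagation. The first is smoothing and the second is pseudo-local. We identify cycles with currents, using the same sign conventions on $Y$ and $Y'$.

\begin{lemma}\label{lem_green}
Let $\cZ_0,C_0$ be as above. In the case of $Y$, suppose that $C_0\in\T_KC$. Then
\[ \Lk(\cZ_0,C_0)=\lim_{\tau\to\infty}\int_{C_0}d^*\Psi_\tau\cZ_0. \]
\end{lemma}

\begin{proof}
Regularize a bounding chain near $C_0$. This gives a compactly supported current $\beta$ of degree $2$, smooth near $C_0$, with $d\beta=\cZ_0$ and $\int_{C_0}\beta=\Lk(\cZ_0,C_0)$. We have
\[ d^*\Psi_\tau\cZ_0=\beta-h_\tau\beta-d(d^*\Psi_\tau\beta). \]
The current $d^*\Psi_\tau\beta$ is compactly supported and smooth near $C_0$, so the last term has integral zero. It remains to show that $\int_{C_0}h_\tau\beta\to0$.

By the spectral theorem, $h_\tau\beta$ converges to an $L^2$ harmonic form $\beta_\infty$ in each of the norms $\|\alpha\|_i=\|(1+\square)^i\alpha\|_{L^2}$. On the compact orbifold $Y'$ this finishes the proof, because $C_0$ is a boundary.

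On $Y$ we must check that integration over $C_0$ is continuous for these norms. Each cusp has coordinates $(\mathbf n,y_1,y_2)$ with $\mathbf n\in\C^2$. Put $y=\sqrt{y_1y_2}$. A cross-section of the cusp is a bundle over a circle, whose fibres are $4$-tori of diameter $O(1/y)$. A unit ball of $\DD$ at height $y$ maps to $Y$ with multiplicity $O(y^4)$. For large $i$, elliptic regularity therefore bounds a $2$-form $\alpha$ and its first three derivatives by $O(y^2\|\alpha\|_i)$. Let $\alpha_0$ be the average of $\alpha$ over the tori. Three applications of the Poincar\'e inequality along the tori give
\[ |\alpha-\alpha_0|\ll y^{-1}\|\alpha\|_i. \]

The ends of $C_0$ are half-cylinders on which $\mathbf n$ is constant. Their area element is $dy/y$ times a fixed length, so this bound is integrable. The integral of $\alpha_0$ over these ends, between any two heights, is proportional to their total degree over the base circle. That degree is zero, since $C_0$ vanishes in Borel--Moore homology. Thus $\int_{C_0}$, defined by truncation in $y$, is continuous for $\|\cdot\|_i$.

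The residual spectrum of $\PGL_2(K)$ consists of characters, which contribute only in degrees $0$, $3$ and $6$. Hence $\beta_\infty$ is cuspidal and rapidly decreasing. The cycle $C_0$ bounds a locally finite chain which is a product in the cusps. Stokes' theorem gives $\int_{C_0}\beta_\infty=0$.
\end{proof}

\begin{proposition}\label{prop_link}
Let $t_1,t_2\in\T_K$. Suppose that $t_1\cZ$, $t_1\cZ'$ and $t_2C'$ vanish in rational homology, and that $t_2C$ vanishes in rational Borel--Moore homology. Then
\[ \Lk(t_1\cZ,t_2C)=\Lk(t_1\cZ',t_2C'). \]
\end{proposition}

\begin{proof}
The Hecke correspondences are symmetric and commute with $d^*\Psi_\tau$. By Lemmas \ref{lem_disjoint} and \ref{lem_green}, it suffices to show for $t\in\T_K$ that
\begin{equation}\label{eq_unfold}
\int_Cd^*\Psi_\tau(t\cZ)=\int_{C'}d^*\Psi_\tau(t\cZ').
\end{equation}
Applying $t$ changes the test functions at finitely many split places, in the same way on both sides. We keep the notation $\Phi$ for the modified function.

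Let $\xi_x=d^*\Psi_\tau\DD_x$, a current on $\DD$ supported within bounded distance of $\DD_x$ and smooth away from it. Only regular $x$ contribute to \eqref{eq_unfold}, and their orbits are free. The left side unfolds to the finite sum
\[ \sum_{m\in F^\times-\{1\}}\Big(\int_{\mathfrak F}\xi_{x_m}\Big)\int_{A(\Af)}\omega(u)\,\Phi(g_Y^{-1}u^{-1}x_m)\,du,\qquad x_m=(m,1,1). \]
The right side unfolds in the same way, with representatives $x'_m=1+z'$, where $z'^2=m\in j^2N(K^\times)$.

In each adelic integral, integrate first along the fibres of the map to $E(\Af)$. At a non-split place, the two fibre integrals over $z^{-1}\in E_v$ are the two sides of \eqref{eq_match} at $(z,N(z)m)$. If $m\notin j^2N(K^\times)$, then the Hasse norm theorem gives a non-split place where these vanish for all $z$. Otherwise $x_m$ and $x'_m$ both exist, and at each split place they differ by an element of $\ker(A_v\to E_v)$. The fibre integrals at finite split places therefore agree. At infinity that kernel preserves the oriented flat $\mathfrak F$, so the archimedean integrals agree as well.
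\end{proof}

\subsection{Application to base change}

Suppose now that $H_1(X)_\m$ is finite. The operator $T_\lambda^2$ acts on $H_0(X)$ and $H_3(X)$ by $(\ell+1)^2$, but $T_\lambda$ does not belong to $\T$. So $\m$ could still occur in these degrees, and we remove them by a device which needs no Hecke operator. Let $e\in\T$ act on $H_1(X)$ as the projection to $H_1(X)_\m$. Such an element exists because this localization is finite. It kills $H_1(X,\Q)$ and, by duality, $H_2(X,\Q)$.

It remains to kill the components of the diagonal in $H_0\otimes H_3$ and $H_3\otimes H_0$. Let $x$ be the vertex $g_{1,\lambda}$, and choose $\sigma\in E_\lambda$ as in Definition \ref{def_good}. In the proof of Proposition \ref{prop_square} we found $(f'f_{g^+})_\chi\neq0$ with $\chi(\sigma)\neq1$. We may therefore assume that
\begin{equation}\label{eq_omega}
\omega(a)=\omega_0(a)-\omega_0(\sigma a)
\end{equation}
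for some integer-valued function $\omega_0$. The element $\sigma$ is pro-$\ell$ with $\ell$ odd, so its reduced norm is a square. Thus $Z(ag_1)$ and $Z(\sigma ag_1)$ lie in the same component of $X$.

The part of the diagonal just mentioned is represented by a linear combination $\Omega$ of the volume forms of the two factors, with locally constant coefficients. We allow for it by the following extension of Proposition \ref{prop_link}.

\begin{lemma}\label{lem_volume}
Let $\tilde e\in\T_K$ act on $Y'$ as $e\otimes e$, and let $t_1,t_2\in J$. Write $t_1t_2\tilde e^2C'=\sum_iZ_i\times Z'_i$, where $Z_i,Z'_i$ are $1$-cycles in the image of $e$. Then, up to a universal sign,
\[ \Lk(t_1\tilde e\cZ,t_2\tilde eC)=\sum_i\Lk_X(Z_i,Z'_i). \]
\end{lemma}

\begin{proof}
Put $C_0=\sum_iZ_i\times Z'_i$. By Lemma \ref{lem_green} on $Y$ and by \eqref{eq_unfold}, the left side equals $\lim_\tau\int_{C_0}d^*\Psi_\tau\cZ'$. Choose rational chains $B_i$ with $\partial B_i=Z_i$, and put $B=\sum_iB_i\times Z'_i$. Stokes' theorem gives
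\[ \int_{C_0}d^*\Psi_\tau\cZ'=B\cdot\cZ'-\int_Bh_\tau\cZ'. \]
The first term is $\pm\sum_i\Lk_X(Z_i,Z'_i)$. The second tends to the integral over $B$ of a harmonic form on $X\times X$. Only the component of bidegree $(2,1)$ contributes, so $\Omega$ plays no part. That component has integral zero, because each $Z'_i$ is rationally null-homologous.
\end{proof}

Choose a finite set $\Sigma_1$ of rational primes, not below $S$, with two properties. The subring of $\T$ generated by the $T_v$ with $v$ above $\Sigma_1$ contains $e$, and it maps onto $\T_\m$. This set depends only on $X$ and $\m$. Let $\bc:\T_K\to\T_\m$ send $T_w$ to $T_v$ for $w\mid v$.

\begin{theorem}\label{thm_bc}
Suppose that $(K,g)$ is good and that the places above $\Sigma_1$ split in $K$. Then $\bc$ is surjective and $\bc(J)^2=0$.
\end{theorem}

\begin{proof}
The choice of $\Sigma_1$ gives the surjectivity of $\bc$ and the existence of $\tilde e$. By condition (3) of Theorem \ref{thm_main}, we can identify $H_1(X)_\m$ with $\T_\m$ in such a way that $\varphi$ is reduction modulo $\m$. The linking form is perfect and the $T_v$ are self-adjoint for it. So it has the form $(x,y)\mapsto\mu(xy)$, where $\mu:\T_\m\to\Q/\Zp$ is non-trivial on every non-zero ideal.

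Let $c\in\T_\m$ be the sum \eqref{eq_sum}, with each $\varphi(Z)$ replaced by the class of $eZ$. It is a unit. Let $t_1,t_2\in J$. The cycle $t_1\tilde e\cZ$ bounds a compact $\Zp$-chain, and $t_2\tilde eC$ vanishes in $H_2^{\mathrm{BM}}(Y)=H^4(Y)$. Their linking number therefore lies in $\Zp$. Lemma \ref{lem_volume} and \eqref{eq_C} now give $\mu(\bc(t_1t_2)c)=0$. So $\mu$ vanishes on the ideal $\bc(J)^2$, which must be zero.
\end{proof}

\section{Geodesics with CM splitting field}\label{sec_cm}

From now on we also assume condition (1) of Theorem \ref{thm_main}. The remaining ingredient is the following result, proved in \S\S\ref{sec_theta}--\ref{sec_sieve}.

\begin{theorem}\label{thm_good}
Let $\Sigma_0$ be a finite set of rational primes, not below $S$, with $p\in\Sigma_0$. There are infinitely many CM fields $K$ which belong to a good pair $(K,g)$ and in which every place of $F$ above $\Sigma_0$ splits.
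\end{theorem}

\subsection{Application to Galois representations}

\begin{proof}[Proof of Theorem \ref{thm_main}]
If $H_1(X)_\m$ is infinite, then $\m$ comes from a cusp form, and we apply the Jacquet--Langlands correspondence and \cite{HLTT}. Suppose that it is finite.

Take $\Sigma_0\supset\Sigma_1\cup\{p\}$, and let $K$ be given by Theorem \ref{thm_good}. We can choose $S_K$ to meet $\Sigma_0$ only in $p$. Apply Proposition \ref{prop_cm} to $\T_\m/\bc(J)$, which is non-zero by Theorem \ref{thm_bc}. We obtain a representation $\bar\rho_K$ with Frobenius polynomial $x^2-a_vx+q_v$ above almost all split places $v$, including all those above $\Sigma_0-\{p\}$. For any two such fields $K,K'$, the restrictions of $\bar\rho_K$ and $\bar\rho_{K'}$ to $\Gal_{KK'}$ are semisimple. They are isomorphic by the Chebotarev and Brauer--Nesbitt theorems.

Fix one such field $K_0$, and a finite Galois extension $M/F$ containing $K_0$ and the field cut out by $\bar\rho_{K_0}$. If $K\not\subset M$, then $\bar\rho_K$ is trivial on $\Gal_{MK}$. It is therefore the restriction of a unique representation $r_K$ of $\Gal(M/F)\cong\Gal(MK/K)$.

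Fix $K_1\not\subset M$. If $K\not\subset MK_1$, then $\Gal_{KK_1}$ maps onto $\Gal(M/F)$, so $r_K\cong r_{K_1}$. Set $\bar\rho_\m=r_{K_1}$. Given $v\notin S$ prime to $p$, we put its residue characteristic in $\Sigma_0$ and choose $K\not\subset MK_1$. This shows that $\bar\rho_\m$ has the required properties at $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lift}]
Let $M_0$ be the field cut out by $\bar\rho_\m$, and consider only fields $K\not\subset M_0$. Then $\bar\rho_K=\bar\rho_\m|_{\Gal_K}$ is irreducible. Proposition \ref{prop_cm} gives a lift $\rho_K$ over $\T_\m/I_K$ with $I_K^4\subset\bc(J)$, and hence with $I_K^8=0$.

The ring $\T_\m$ has finitely many ideals. So a single ideal $I$ occurs as $I_K$ for arbitrarily large $\Sigma_0$, with $K$ outside any given finite extension of $F$. We repeat the preceding descent with these fields, taking $M\supset M_0$. In place of the Brauer--Nesbitt theorem we use the fact that a lift of an absolutely irreducible representation is determined by its characteristic polynomials \cite[Theorem 2.22]{Che}.
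\end{proof}

\subsection{The proof of Theorem \ref{thm_good}, by reversing orientation}\label{sec_theta}

After conjugating $U$, we may assume that $\varphi_1\neq0$. Let $o$ now denote the vertex fixed by $U_\lambda$. Let $\cR\subset D$ be a maximal order which corresponds to $U$ outside $S$ and above $\ell$. The letter $r$ denotes a rational prime.

Let $G^-$ be the variety over $\Q$ of conjugate-linear automorphisms of $D$. Condition (1) says that it has a rational point. If $y\in G^-(\Q)$, then $y^2=\Ad(\gamma)$ for some $\gamma\in D^\times$. By Hilbert's Theorem 90 we can scale $\gamma$ so that $y(\gamma)=\gamma$. Its reduced trace and norm are then rational.

If $r$ is not below $S$, or $r=\ell$, identify $\cR_r$ with $M_2(\cO_F\otimes\Z_r)$. Call $y\in G^-(\Q_r)$ \emph{integral} if it preserves $\cR_r$. In that case $y(x)=b\bar xb^{-1}$ with $b\in\cR_r^\times$, and $y^2=\Ad(b\bar b)$.

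\begin{lemma}\label{lem_theta}
There are an element $\theta\in G^-(\Q)$ and a finite set of primes $\Sigma$, containing $\Sigma_0$ and the primes below $S$, with the following properties.
\begin{enumerate}
\item The primes of $\Sigma-\Sigma_0$ are banal, and $\theta$ is integral outside $\Sigma$ and at $\Sigma_0\cup\{\ell\}$.
\item At places above $\Sigma_0\cup\{\ell\}$, the reduction of $\theta^2$ is an involution. It has two rational fixed points on $\mathbb P^1$ above $\Sigma_0$, and none above $\ell$.
\item We have $\theta^4\in U$, and $\theta^4$ fixes every vertex within distance $n$ of $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose local elements $y_r\in G^-(\Q_r)$ of order $4$. For $r\in\Sigma_0$ take $y_r$ integral with $b=\diag(\alpha,1)$, where $\alpha\bar\alpha=-1$. For $r=\ell$ take $b=(b_1,1)$, where $b_1^2$ is a non-square unit of $\Z_\ell$.

For the other primes below $S$, fix $y_0\in G^-(\Q)$ and a corresponding element $\gamma_0$. Then $\delta\mapsto\Trd(\delta y_0(\delta)\gamma_0)$ is a non-degenerate quadratic form in eight variables over $\Q_r$. Its zeros are Zariski dense in the corresponding quadric, so one of them is invertible. For this $\delta$, take $y_r=\Ad(\delta)y_0$.

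Let $\mathcal P$ be the set of all other banal primes which split in $F$. Their Frobenius elements are dense in the complement of a proper open subgroup of $\Gal_F$, namely the subgroup on which the mod $p$ cyclotomic character is $\pm1$. So no non-trivial quadratic Hecke character is trivial at all places above $\mathcal P$. Together with strong approximation for $D^1$, this shows that $G(F)$ is dense in the group of finite adelic points away from $\mathcal P$.

We can therefore find $\theta$ close to each chosen $y_r$ and integral at all other primes outside $\mathcal P$. It fails to be integral at only finitely many $r\in\mathcal P$. At each of these, $F$ and $D$ are split, so the coset $D^1(F\otimes\Q_r)\theta$ contains an element of order $4$. We approximate these elements too, by multiplying $\theta$ by an element of $D^1(F)$, and we add these primes to $\Sigma$. All the required conditions are open, so they hold if the approximations are close enough.
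\end{proof}

Write $\theta^2=\Ad(u)$ with $\theta(u)=u$. Let $\Lambda\subset D^1(F)$ be a congruence subgroup normalized by $\theta$, which is maximal outside $\Sigma$ and sufficiently small at $\Sigma$. For $\delta\in\Lambda$ put
\[ y_\delta=\Ad(\delta)\theta,\qquad\gamma_\delta=\delta\,\theta(\delta)\,u. \]
Then $y_\delta^2=\Ad(\gamma_\delta)$ and $y_\delta(\gamma_\delta)=\gamma_\delta$, and $y_\delta$ has the properties listed in Lemma \ref{lem_theta}. Scale $u$ by $\Q^\times$ so that every $\gamma_\delta$ lies in $\cR$ and is a unit outside $\Sigma$. We obtain integers
\[ \nu=\Nrd(u),\qquad t(\delta)=\Trd(\gamma_\delta),\qquad\Delta(\delta)=t(\delta)^2-4\nu. \]
We may assume that the valuation of $\Delta(\delta)$ at each $r\in\Sigma$ is independent of $\delta$.

Let $x\neq x'$ be vertices at distance $n$ from $o$ with the same parent. We identify them with elements of $G(\Af)$ which are trivial away from $\lambda$. Comparing two such vertices is a device from the work of Cornut and Vatsal on Heegner points \cite{Cor,Vat}. Put $\psi=\varphi_x-\varphi_{x'}$ on $\Gamma_x\cap\Gamma_{x'}$. Then
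\begin{equation}\label{eq_psi}
\psi(y_\delta^4)=\psi^+(\delta)+\psi(\theta^4),\qquad\psi^+=\sum_{i=0}^3\psi\circ\theta^i\in\Hom(\Lambda,k).
\end{equation}

\begin{lemma}\label{lem_noncong}
The homomorphism $\psi^+$ is non-zero on every congruence subgroup of $\Lambda$.
\end{lemma}

\begin{proof}
Let $W=\varinjlim\Hom(\Lambda',k)$, the limit being over congruence subgroups of $D^1(F)$. By strong approximation, the conjugation action on $W$ extends to a smooth action of $D^1(\Af)$. For $\kappa\in\SL_2(F_\lambda)$ and a vertex $z$ we have $\kappa\varphi_z=\varphi_{\kappa z}$.

The class $\varphi_o=\varphi_1$ is non-zero in $W$. Indeed, the elements of $\Gamma_1$ which come from $D^1(F)$ form a subgroup of $2$-power index. The preimage of $U$ in $D^1(\Af)$ has no quotient of order $p$, since the places of $S$ are banal and $\SL_2(\cO_v)$ is perfect for $v\notin S$.

Next, $\varphi_x\neq\varphi_{x'}$ in $W$. Otherwise, translating by $\SL_2(F_\lambda)$, we would find $\varphi_z=\varphi_o$ for every $z$ at even distance from $o$. The sum over the vertices at distance $2$ would give $a_\lambda^2-(\ell+1)=\ell(\ell+1)$, contrary to condition (4).

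The classes $\psi\circ\theta$ and $\psi\circ\theta^3$ are fixed by the stabilizer of $o$ in $\SL_2(F_\lambda)$, because $\theta$ exchanges $U_\lambda$ and $U_{\bar\lambda}$. The class $\psi\circ\theta^2$ is fixed by the common stabilizer of $u^{-1}x$ and $u^{-1}x'$. By Lemma \ref{lem_theta}, these two vertices lie in a different branch from $x$, as seen from $o$.

Identify the vertices at distance $n$ from $o$ with $\mathbb P^1(\Z/\ell^n)$. Let $\kappa=1+\ell^{n-1}\epsilon$, where $\epsilon\in M_2(\Z_\ell)$ is nilpotent and kills a lift of the line $u^{-1}x$. Then $\kappa$ fixes $o$, $u^{-1}x$ and $u^{-1}x'$, and we can scale $\epsilon$ so that $\kappa x=x'$. It follows that
\[ (1-\kappa)\psi^+=(1-\kappa)^2\varphi_x. \]
This is non-zero, since $(1-\kappa)\varphi_x\neq0$, the element $\kappa^\ell$ fixes $\varphi_x$, and $\ell\neq p$.
\end{proof}

\begin{proposition}\label{prop_sieve}
There are elements $\delta\in\Lambda$, with $|t(\delta)|$ arbitrarily large, such that $\psi(y_\delta^4)\neq0$ and $r^2\nmid\Delta(\delta)$ for every $r\notin\Sigma$.
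\end{proposition}

Let us deduce Theorem \ref{thm_good}. For such a $\delta$, take $K=F(\gamma_\delta)=F(\sqrt{\Delta(\delta)})$ and $g=x$. The squarefree part of $\Delta(\delta)$ tends to infinity, so we obtain infinitely many biquadratic CM fields.

By Lemma \ref{lem_theta}, the places above $\Sigma_0$ split in $K$ and are of type (a), and the second condition of Definition \ref{def_good} holds. The other places above $\Sigma$ are banal. A place above $r\notin\Sigma$ is of type (a) if $r\nmid\Delta(\delta)$. Otherwise it is ramified in $K$ and prime to $p$, and so is of type (b).

Finally, choose $\sigma\in E_\lambda$ with $\sigma x=x'$. The element $y_\delta^4$ lies in $E(F)\cap E_g$. Hence $\varphi_x(y_\delta^4)$ and $\varphi_{x'}(y_\delta^4)$ are obtained from $\varphi(Z(g))$ and $\varphi(Z(\sigma g))$ by multiplying by the same scalar. They are different, so $(K,g)$ is good.

\subsection{The proof of Proposition \ref{prop_sieve}, by sieving}\label{sec_sieve}

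We follow the usual scheme for squarefree values on homogeneous varieties; compare \cite{BG}. The main point is a sharp bound for the fibres of $t$.

Embed $D^1(F)$ in $\SL_2(\C)$, and let $\|\cdot\|$ be the operator norm. The function $t$ extends to a non-zero Hermitian form on $M_2(\C)$, which therefore does not vanish on all matrices of rank one. Choose a small bisector for the Cartan decomposition in which $|t(\delta)|\asymp\|\delta\|^2$ for large $\|\delta\|$. Let $\Lambda(B)$ be the set of $\delta\in\Lambda$ in this bisector with $B/2<\|\delta\|\leq B$.

We need two counting results of Gorodnik and Nevo \cite[Corollaries 1.8 and 1.13, \S\S5, 7]{GN}.
\begin{itemize}
\item[(C1)] We have $|\Lambda(B)|\asymp B^4$, and $\Lambda(B)$ equidistributes among the cosets of any fixed subgroup of finite index in $\Lambda$.
\item[(C2)] There is a constant $c>0$ such that each coset of a principal congruence subgroup $\Lambda'\subset\Lambda$ contains $O(B^4/[\Lambda:\Lambda']+B^{4-c})$ elements of norm at most $B$, uniformly in $\Lambda'$.
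\end{itemize}
The second rests on the uniform spectral gap for congruence subgroups.

\begin{lemma}\label{lem_fibre}
For each $\varepsilon>0$, the fibres of $t$ on $\Lambda(B)$ have size $O_\varepsilon(B^{2+\varepsilon})$.
\end{lemma}

\begin{proof}
Fix a value $t$. For large $B$ the integer $\Delta=t^2-4\nu\ll B^4$ is positive and not a square. We identify each field $\Q(\gamma_\delta)$ in the fibre with a fixed real quadratic field $L=\Q(\gamma)$.

Form the algebra $D\oplus D\vartheta$, where $\vartheta d=\theta(d)\vartheta$ and $\vartheta^2=u$. The elements $y=\delta\vartheta$ satisfy $y^2=\gamma_\delta$. Any two elements $y,y'$ of the fibre are conjugate under $D^\times$. Indeed, by the Skolem--Noether theorem we may suppose that $y^2=y'^2$. Then $y'y^{-1}$ is an element of $LF$ with norm one to $L$, and Hilbert's Theorem 90 applies. The centralizer of $y$ in $D^\times$ is $L^\times$.

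The order $\cO=\Q(\gamma_\delta)\cap\cR$ contains $\Z[\gamma]$, so there are $O(B^\varepsilon)$ possibilities for it. We claim that two elements of the fibre with the same order are conjugate under $\cR_r^\times$ for every $r$.

If $r\in\Sigma$, then $\Q_r[u]\vartheta$ is a transversal to the conjugacy class of $\vartheta$, on which the trace and norm of $y^2$ are local coordinates. The claim follows from the inverse function theorem, since $\Lambda$ is small at $r$.

If $r\notin\Sigma$, then $y$ acts as a conjugate-linear bijection of $(\cO_F\otimes\Z_r)^2$. The ring of multipliers of this lattice in $LF\otimes\Q_r$ is stable under $y$, so it equals $\cO_F\otimes\cO_r$ by \'etale descent. Quadratic orders are Gorenstein, so the lattice is free of rank one over this ring. In a basis we have $y(z)=s\bar z$ with $s\bar s=\gamma$. Two choices of $s$ differ by a unit of norm one. Hilbert's Theorem 90 for the \'etale extension $\cO_F\otimes\cO_r$ of $\cO_r$ shows that they differ by a change of basis. This proves the claim.

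Consequently the $\cR^\times$-conjugacy classes in the fibre with a given order $\cO$ inject into $\operatorname{Pic}(\cO)$. For $\delta\in\Lambda(B)$ we have $\|\gamma_\delta\|\ll B^2\ll|t|$, so the axis of $\gamma_\delta$ passes within a bounded distance of the base point of $\mathbb H^3$. The number of such elements in one class is bounded by a constant times the length of the axis modulo $\cO^\times$. This is $O(\operatorname{Reg}(\cO))$. The class number formula gives $|\operatorname{Pic}(\cO)|\operatorname{Reg}(\cO)\ll\Delta^{1/2+\varepsilon}$, and the lemma follows.
\end{proof}

For $r\notin\Sigma$, let $\varrho_r$ be the proportion of $\delta\in\SL_2(\cO_F\otimes\Z_r)$ with $r^2\mid\Delta(\delta)$. Up to a unit, $\gamma_\delta$ is $b\bar b$, where $b$ runs over the integral matrices with a fixed unit determinant. Taking $b$ diagonal shows that $\varrho_r<1$, because $r\geq5$. Over $\bar{\mathbb F}_r$, the function $t$ becomes the trace of a product of two independent matrices with fixed determinants. It is smooth except where that product is scalar, a locus of codimension $3$. Hence $\varrho_r\ll r^{-2}$, and $\varrho=\prod_{r\notin\Sigma}(1-\varrho_r)$ is positive.

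Fix a large number $M$, and let $c'=\min(c,1)/14$. We divide the primes $r\notin\Sigma$ into three ranges.

\emph{The range $r\leq M$.} The conditions $r^2\nmid\Delta(\delta)$ for these $r$ define a union of cosets of a congruence subgroup, of density at least $\varrho$. By \eqref{eq_psi} and Lemma \ref{lem_noncong}, the condition $\psi(y_\delta^4)\neq0$ holds on at least half of each coset. By (C1), at least $(\varrho/2-o(1))|\Lambda(B)|$ elements of $\Lambda(B)$ satisfy all these conditions.

\emph{The range $M<r\leq B^{c'}$.} There are at most $r^{12}$ cosets of level $r^2$. By (C2), the number of $\delta\in\Lambda(B)$ with $r^2\mid\Delta(\delta)$ for some $r$ in this range is
\[ \ll\sum_r\big(B^4r^{-2}+r^{12}B^{4-c}\big)\ll B^4/M+o(B^4). \]

\emph{The range $r>B^{c'}$.} We count the possible values $|t|\ll B^2$, following Estermann \cite{Est}. For a given $r$ they lie in at most two classes modulo $r^2$. The primes $r\leq B^{4/3}$ therefore account for $O(B^{2-c'}+B^{4/3})$ values. For larger $r$ we have $t^2-dr^2=4\nu$ with $0<d\ll B^{4/3}$. For each $d$, this equation has $O(\log B)$ solutions in our range. By Lemma \ref{lem_fibre}, the total number of corresponding $\delta\in\Lambda(B)$ is $o(B^4)$.

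If $M$ is large enough, the last two ranges remove fewer elements than the first supplies, for all large $B$. This proves Proposition \ref{prop_sieve}, and with it Theorems \ref{thm_good}, \ref{thm_main} and \ref{thm_lift}. \qed

\end{document}
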